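\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathtools,a4wide,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bW}{\mathbf W}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esup}{ess\,sup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Nonlinear instability of Landau solutions]{Nonlinear instability of Landau solutions to the Navier--Stokes system at high Reynolds number}
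\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landau solutions are known to be asymptotically stable when the point force driving them is small. We treat large forces. Let $R$ be the Reynolds number of the jet. We construct smooth compactly supported perturbations of size $\exp(-R^{\beta})$, with $\beta>0$, for which every weak solution reaches size $R$ in $L^{3,\infty}$ and departs from the jet by a relative error of order one. Hence the threshold for stability in $L^3$ is smaller than every power of the Reynolds number. The result is local: no energy inequality is assumed, and nothing is assumed near the singular point or on a boundary. We also show that infinitesimal perturbations are amplified by a factor $\exp(\beta' R)$.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid which fills $\R^3$ and is driven by a force $f$ obeys
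\begin{equation}\label{NS}
\begin{cases}
u_t-\Delta u+(u\cdot\nabla)u+\nabla p=f,\\
\nabla\cdot u=0,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
The spaces $L^3$ and $L^{3,\infty}$ are critical for its scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$. For a point force $f=b(c)\delta_0e_1$, Landau \cite{La} found the stationary solutions
\begin{equation}\label{vc}
v_c^1=2\frac{c|x|^2-2x_1|x|+cx_1^2}{|x|(c|x|-x_1)^2},\qquad
v_c^j=2\frac{x_j(cx_1-|x|)}{|x|(c|x|-x_1)^2}\quad(j=2,3),
\end{equation}
where $c>1$ and $b(c)=\frac{8\pi c}{3(c^2-1)}\big(2+6c^2-3c(c^2-1)\ln\frac{c+1}{c-1}\big)$. Up to rotation, they are the only nonzero $(-1)$-homogeneous stationary solutions which are smooth away from the origin \cite{Sv}. They also give the far field of small exterior flows \cite{KS}. The difference $w=u-v_c$ solves
\begin{equation}\label{PNS}
\begin{cases}
w_t-\Delta w+(w\cdot\nabla)w+(w\cdot\nabla)v_c+(v_c\cdot\nabla)w+\nabla\pi=0,\\
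\nabla\cdot w=0,\\
w(x,0)=w_0(x).
\end{cases}
\end{equation}

For large $c$, that is for small force, Karch and Pilarczyk \cite{KP} proved asymptotic stability in $L^2$; see also \cite{KPS}. Li, Zhang and Zhang \cite{LZZ} proved it in $L^3$. They found universal constants $c_3,\varepsilon_0,C$ such that, for $c>c_3$ and $\|w_0\|_{L^3}<\varepsilon_0$, system \eqref{PNS} has a global solution which tends to zero and satisfies
\begin{equation}\label{LZZ}
\sup_t\|w(t)\|_{L^3}\le C\|w_0\|_{L^3}.
\end{equation}
Extensions to other spaces, flows and domains are in \cite{BP,BW,DWZ,ZZ}. Bradshaw and Wang \cite{BW} also showed that small perturbations in $L^{3,\infty}$ need not decay. In all these works the background is small enough for the viscosity to absorb the terms containing $v_c$.

A real jet corresponds to the opposite limit $c\downarrow1$. Put
\[
R=\Big(\frac{32}{c-1}\Big)^{1/2},\qquad\text{so that}\qquad b(c)\sim\frac\pi3R^2 .
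\]
At distance $1$ from the source the jet has radius $8/R$ and speed $R^2/8$. Thus $R$ is its Reynolds number. In experiments such jets break up \cite{Re}. The usual explanation replaces the jet by the parallel flow with Schlichting's profile
\begin{equation}\label{W}
W(y)=(1+|y|^2)^{-2},\qquad y\in\R^2 .
\end{equation}
Batchelor and Gill \cite{BG} identified a helical inviscid instability of this flow. It was computed in \cite{LS,Mo}, and nonparallel effects were studied in \cite{SH}. Analytic criteria for such instabilities have recently been given in \cite{DMS}.

These works do not yield a statement about \eqref{PNS}. A growing wave is carried downstream to a region where it decays, so it is not an eigenfunction. Moreover, for large force there is no energy estimate near the source, and whatever happens there is transmitted at once by the pressure. We know of no rigorous result on the growth of small perturbations of a Landau solution. We prove two such results here.

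\subsection{Nonlinear instability}

Our results hold for the following very large class of solutions.

\begin{definition}\label{def}
Let $B$ be a ball with $0\notin\overline B$ and let $w_0\in L^2(B)$. A divergence-free field $w\in L^\infty(0,T;L^2(B))\cap L^2(0,T;H^1(B))$ is a weak solution of \eqref{PNS} in $B\times(0,T)$ with datum $w_0$ if
\[
\int_0^T\!\!\int_B w\cdot(\phi_t+\Delta\phi)+(w\otimes w+w\otimes v_c+v_c\otimes w):\nabla\phi\,dx\,dt+\int_Bw_0\cdot\phi(0)\,dx=0
\]
for all divergence-free $\phi\in C_c^\infty(B\times[0,T))$. For the linearized system we omit $w\otimes w$.
\end{definition}

This includes restrictions to $B$ of weak solutions in the sense of \cite{KP}. By interior regularity for the Stokes system, it also includes $L^3$ mild solutions in the sense of \cite{LZZ}.

\begin{theorem}\label{main}
There exist positive constants $\beta,\delta,R_0$ and $C_m$ $(m\in\mathbb N)$ with the following properties. Let $R\ge R_0$, $\cO_R=B(e_1,8R^{-2/5})$ and $t_R=64R^{2\beta-3}$. There is $w_0\in C^\infty_{c,\sigma}(B(e_1,\frac12))$ with
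\[
\|w_0\|_{L^p}\le e^{-R^\beta}\quad(1\le p\le\infty),\qquad \|w_0\|_{C^m}\le C_me^{-R^\beta},
\]
such that the following holds for every weak solution $w$ of \eqref{PNS} in $\cO_R\times(0,t_R)$ whose datum lies within $e^{-R^{3\beta}}$ of $w_0$ in $L^2(\cO_R)$.

\noindent $(i)$ We have $\esup_{0<t<t_R}\|w(t)\|_{L^{3,\infty}(\cO_R)}\ge R$.

\noindent $(ii)$ The relative errors $D_p(t)=\|w(t)\|_{L^p(\cO_R)}/\|v_c\|_{L^p(\cO_R)}$ satisfy
\[
\esup_{0<t<t_R}\big(D_2(t)+D_\infty(t)\big)\ge\delta .
\]
More precisely, if this supremum is at most $R^\beta$, then $D_p(t)\ge\delta$ for all $2\le p\le\infty$ and almost all $t\in(t_R-R^{-3},t_R)$.
\end{theorem}

Let $\varepsilon_*(c)$ be the supremum of the $\varepsilon\ge 0$ such that every $w_0\in C^\infty_{c,\sigma}(\R^3)$ with $\|w_0\|_{L^3}<\varepsilon$ generates at least one global solution of \eqref{PNS} with $\esup_t\|w(t)\|_{L^3}\le1$. Here a global solution is a weak solution in all the cylinders allowed by Definition \ref{def}. By \eqref{LZZ}, $\varepsilon_*(c)$ is bounded below for $c>c_3$.

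\begin{corollary}\label{cor}
Let $R\ge R_0$.

\noindent $(i)$ We have $\varepsilon_*(c)\le e^{-R^\beta}$. In particular there is no polynomial stability threshold.

\noindent $(ii)$ There is a divergence-free $\tilde w_0\in C^\infty(\R^3\setminus\{0\})$ with $|\tilde w_0(x)|\le2e^{-R^\beta}/|x|$ for which the jet breaks down at every scale: each global solution with this datum satisfies
\[
\esup_{0<t<16^jt_R}\|w(t)\|_{L^{3,\infty}(4^j\cO_R)}\ge R\qquad\text{for all }j\in\mathbb Z .
\]
\end{corollary}

Part $(i)$ is immediate. For $(ii)$, take $\tilde w_0=\sum_j4^{-j}w_0(4^{-j}x)$, whose terms have disjoint supports, and use the scaling.

\begin{remark}
Theorem \ref{main} is unaffected by walls, a nozzle, or forces acting outside $\cO_R$. For instance it applies to all Leray solutions when the source is smoothed out. Since the datum may be varied, it also applies, after rescaling, far downstream in any stationary flow equal to $v_c+o(|x|^{-1})$ at infinity. Local solutions with bounded $D_2+D_\infty$ exist, by Section \ref{S4}. We neither use nor prove existence of solutions near the singular point.
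\end{remark}

\subsection{Exponential amplification}

For infinitesimal perturbations we obtain the first power of $R$ in the exponent. This is the order one expects from the strain rate $R^3$ and the transit time $R^{-2}$.

\begin{theorem}\label{amp}
There is $\beta'>0$ such that the following holds for large $R$, with $B=B(e_1,\frac12)$. There exists a nonzero $w_1\in C^\infty_{c,\sigma}(B)$ such that every weak solution of the linearized system in $B\times(0,R^{-2})$ with datum $w_0=w_1$ satisfies
\[
\esup_{0<t<R^{-2}}\|w(t)\|_{L^p(B)}\ge e^{\beta'R}\|w_0\|_{L^p}\qquad(2\le p\le\infty).
\]
The same holds for the nonlinear system \eqref{PNS} with datum $w_0=aw_1$, if $a>0$ is small enough depending on $R$.
\end{theorem}

Thus \eqref{LZZ} cannot hold near $w_0=0$ with a constant $C<e^{\beta'R}$, however small the data are.

\begin{remark}
These are statements about large $R$. They do not decide whether a fixed $v_c$ is stable under perturbations much smaller than $e^{-R^\beta}$. Our $\beta$ is small. Theorem \ref{amp} suggests that data of size $e^{-\kappa R}$ already suffice in Theorem \ref{main}, but we do not prove this.
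\end{remark}

\subsection{The parallel jet}

Both theorems rest on the instability predicted in \cite{BG}, of which we give a complete proof.

\begin{theorem}\label{BGthm}
The Euler system in $\R_z\times\R^2_y$, linearized at $W(y)e_1$, has a nonzero solution $e^{\lambda t+iz}(\phi(y),p(y))$ with $\re\lambda>0$, $\phi\in L^2(\R^2)$ and $p\in H^1(\R^2)$.
\end{theorem}

\textbf{Scheme of the proof and organization of the paper.}
From now on we use the units of the jet. With $\ep=1/R$, we write $x=e_1+8\ep(z,y)$, measure time in units of $64\ep^3$, and measure velocity in units of $1/(8\ep^2)$. The viscosity becomes $\ep$, and $L^3$ and $L^{3,\infty}$ norms are divided by $R$. The field $v_c$ becomes a field $U$ close to $W(y)e_1$. The cylinder in Theorem \ref{main} becomes $B_\ell\times(0,T)$ with
\begin{equation}\label{lT}
\ell=\ep^{-3/5},\qquad T=R^{2\beta}.
\end{equation}

In Section \ref{S2} we prove Theorem \ref{BGthm} by Pontryagin's invariant subspace theorem; see \cite{LZ} for its use in Hamiltonian stability problems. In Section \ref{S3} we construct a nonlinear wave $g$ on the parallel jet which grows from size $e^{-\gamma T}$ to size one. This step follows the approach of \cite{GS,Gr}; compare \cite{AO} for columnar Euler flows.

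The main difficulty is the unknown flow outside $B_\ell$. It induces inside $B_\ell$ a harmonic velocity field which is arbitrary in time and only polynomially small, hence far larger than the initial wave. We must show that it cannot cancel the wave. In Section \ref{S4} we prove that the wave survives in a model system forced by any slowly varying field. In Section \ref{S5} we prove that every weak solution of moderate size agrees, up to a negligible error, with a solution of one of these model systems. This is done by an iteration on about $T$ nested balls. Each step uses a variant of the local pressure projections of \cite{Wo,Kw}.

Section \ref{S6} proves Theorem \ref{amp} by duality. That convective instability produces exponentially large transients is a known principle for model problems \cite{CC}; see also \cite{DSZ}.

\textbf{Notations.}

$\bullet$ $B_r=B(0,r)$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The subscript $\sigma$ means divergence free.

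$\bullet$ $\|\cdot\|_p$ is the $L^p$ norm, and $\|f\|_{L^{3,\infty}}=\sup_{s>0}s\,|\{|f|>s\}|^{1/3}$.

$\bullet$ $\QQ=\nabla\Delta^{-1}\dv$, $\PP=1-\QQ$, and $\cB(f,g)=f\cdot\nabla g+g\cdot\nabla f$.

$\bullet$ $\bW=We_1$ and $n=\nabla W$, so that $n\cdot e_1=0$. Vectors are written $v=(v_1,v_\perp)$, and $\xi=(k,\eta)$ is dual to $(z,y)$.

$\bullet$ $C$ and $\kappa$ denote large and small positive constants independent of $R$, which is always large.

\section{Proof of Theorem \ref{BGthm}}\label{S2}

Let $r=|y|$, $a=r/(1+r^2)$ and $Q=aW'$, where $'=d/dr$. For a mode proportional to $e^{i(z+\theta-\omega t)}$, the Rayleigh equation of \cite{BG} for $\varphi=r\phi_r$ is
\begin{equation}\label{Ray}
-(a\varphi')'+\frac\varphi r+\frac{Q'}{W-\omega}\varphi=0 .
\end{equation}
A direct calculation gives
\[
Q'=-K(W-\omega_*),\qquad \omega_*=\frac9{16},\qquad K=\frac{128r}{(1+r^2)^3(7+3r^2)}>0 .
\]
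Let $\mathcal X$ be the space of functions on $(0,\infty)$ with $\|\varphi\|_{\mathcal X}^2=\int(a|\varphi'|^2+|\varphi|^2/r)\,dr<\infty$. Since $a\le r$, a cutoff argument shows that $C_c^\infty(0,\infty)$ is dense in $\mathcal X$.

\begin{lemma}\label{neg}
There is $\varphi\in\mathcal X$ with $\|\varphi\|_{\mathcal X}^2<\int K\varphi^2dr$.
\end{lemma}

\begin{proof}
Take $\varphi=r(1+r^2)^{-3/2}$ and put $s=r^2$. Then
\[
\|\varphi\|_{\mathcal X}^2=\int_0^\infty\frac{(1-2s)^2}{2(1+s)^6}+\frac1{2(1+s)^3}\,ds=\frac{19}{60},\qquad
\int K\varphi^2dr=\int_0^\infty\frac{64}{7+3s}\,\frac{s\,ds}{(1+s)^6}.
\]
The measure $s(1+s)^{-6}ds$ has mass $1/20$ and mean $2/3$. By Jensen's inequality the last integral is at least $16/45$, which exceeds $19/60$.
\end{proof}

\begin{lemma}\label{Jac}
Let $\omega\in\R$, and let $I\subset(0,\infty)$ be an open interval on which $W\ne\omega$. Suppose that a real $\varphi\in\mathcal X$ solves \eqref{Ray} on $I$ and vanishes at those endpoints of $I$ which lie in $(0,\infty)$. Then $\varphi=0$ on $I$.
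\end{lemma}

\begin{proof}
For real $\psi\in C_c^\infty(I)$, integration by parts gives
\begin{equation}\label{Jacobi}
\int a\psi'^2+\frac{Q'}{W-\omega}\psi^2\,dr=\int a(W-\omega)^2\Big|\Big(\frac\psi{W-\omega}\Big)'\Big|^2dr\ge0 .
\end{equation}
The function $Q'/(W-\omega)$ is $O(1/r)$ at $0$ and at $\infty$, including for $\omega=0$ and $\omega=1$. It is $O(1/|r-r_0|)$ at an endpoint $r_0\in(0,\infty)$. By Hardy's inequality, the left side of \eqref{Jacobi} is continuous on the closure of $C_c^\infty(I)$ in $\mathcal X$. This closure contains $\varphi1_I$. Testing \eqref{Ray} with $\varphi1_I$ now gives $\int_I\varphi^2/r\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BGthm}]
The map $j:\mathcal X\to L^2(0,\infty)$, $j\varphi=\sqrt K\varphi$, is compact because $rK\to0$ at $0$ and at $\infty$. Put
\[
A=1-jj^*,\qquad S=(W-\omega_*)A .
\]
Suppose that $Sf=(\omega-\omega_*)f$ with $f\ne0$, and let $\varphi=j^*f$. Then
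\begin{equation}\label{eig}
-(a\varphi')'+\varphi/r=\sqrt Kf,\qquad (W-\omega)f=(W-\omega_*)\sqrt K\varphi .
\end{equation}
Hence $\varphi\ne0$, $\varphi\in C^1(0,\infty)$, and \eqref{Ray} holds.

We claim that $\omega\notin\R$. Otherwise we may take $\varphi$ real, and there are three cases.

If $\omega\notin(0,1)$, Lemma \ref{Jac} with $I=(0,\infty)$ gives $\varphi=0$.

If $\omega\in(0,1)\setminus\{\omega_*\}$, then $f\in L^2$ and \eqref{eig} force $\varphi$ to vanish at the point where $W=\omega$. Lemma \ref{Jac} on both sides of this point gives $\varphi=0$.

If $\omega=\omega_*$, then $-(a\varphi')'+\varphi/r=K\varphi$. If $\varphi$ had no zero, the substitution in \eqref{Jacobi}, with $\varphi$ in place of $W-\omega$, would give $\|\psi\|_{\mathcal X}^2\ge\int K\psi^2$ for all $\psi$. This contradicts Lemma \ref{neg}. So $\varphi(r_0)=0$ for some $r_0>0$. On one of $(0,r_0)$ and $(r_0,\infty)$ we have $W\neq\omega_*$. There $\varphi=0$ by Lemma \ref{Jac}, and then $\varphi=0$ everywhere by ODE uniqueness. This proves the claim.

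In particular $A$ is injective, hence invertible. Its negative spectral subspace has finite dimension $\iota$, and $\iota\ge1$ by Lemma \ref{neg}. Thus $L^2$ with the form $\langle Af,g\rangle$ is a Pontryagin space with $\iota$ negative squares, and $S$ is bounded and self-adjoint for this form. Pontryagin's theorem \cite{Po,Bo} states that such an operator has an invariant subspace of dimension $\iota$. So $S$ has an eigenvalue, which is not real. Taking the complex conjugate if necessary, we obtain a nonzero solution $\varphi\in\mathcal X$ of \eqref{Ray} with $\im\omega>0$.

Put $\lambda=-i\omega$ and
\[
p=-ia\big((W-\omega)\varphi'-W'\varphi\big),\quad \phi_r=\frac\varphi r,\quad \phi_\theta=\frac{-p}{r(W-\omega)},\quad \phi_z=\frac{iW'\varphi/r-p}{W-\omega}.
\]
After multiplication by $e^{\lambda t+iz+i\theta}$, these satisfy the linearized Euler system for $r>0$. Since $\varphi\in\mathcal X$, the velocity, $p$ and $p/r$ belong to $L^2(r\,dr)$, and so does $p'=-i(W-\omega)\phi_r$. A point has zero $H^1$ capacity in the plane, so the equations hold across the axis.
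\end{proof}

\section{The linear operator $L$ and the growing wave}\label{S3}

For divergence-free $\rho$ we have
\begin{equation}\label{L}
L\rho:=-\PP\cB(\bW,\rho)=-W\partial_z\rho-(n\cdot\rho)e_1+2\nabla\Delta^{-1}\partial_z(n\cdot\rho).
\end{equation}
Let $L_k$ be the operator on $L^2(\R^2;\mathbb C^3)$ obtained from the right side by putting $\partial_z=ik$; its last term is zero for $k=0$. By Theorem \ref{BGthm}, $L_1$ has an eigenvalue with real part $\gamma_0>0$.

On $\R^3$, or on $\mathbb T\times\R^2$ with any period in $z$, we consider
\begin{equation}\label{rho}
\partial_t\rho-\ep\Delta\rho+\PP\big[\cB(\bW+a,\rho)+\rho\cdot\nabla\rho\big]=\PP f,\qquad\rho(0)=0 .
\end{equation}
Let $s\in\{4,7\}$, $a\in L^\infty_tW^{s+1,\infty}$ and $f\in L^\infty_tH^s$. The field $a$ need not be divergence free. By standard parabolic theory, \eqref{rho} has a solution in $C_tH^s\cap L^2_tH^{s+1}$, which continues as long as its $H^s$ norm is bounded.

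\begin{lemma}\label{energy}
There are a number $k_*\ge1$, independent of the period, and a norm $\cN$ equivalent to that of $H^s$ such that
\[
\frac{d}{dt}\cN(\rho)\le\Big(\frac{\gamma_0}2+Cm\Big)\cN(\rho)+C\|P_*\rho\|_2+C\|f\|_{H^s},
\]
where $m=\|a\|_{W^{s+1,\infty}}+\|\rho\|_{H^s}$ and $P_*$ is the projection onto $|k|\le k_*$.
\end{lemma}

\begin{proof}
Let $\mathcal D=\partial_t+(\bW+a+\rho)\cdot\nabla-\ep\Delta$ and $q=n\cdot\rho$. Then
\[
\mathcal D\rho=-qe_1+2\nabla\Delta^{-1}\partial_zq+F,\qquad F=\QQ\big((a+\rho)\cdot\nabla\rho\big)-\PP(\rho\cdot\nabla a)+\PP f .
\]
Because $\dv\rho=0$, the divergence of $(a+\rho)\cdot\nabla\rho$ contains only first derivatives. Hence $\|F\|_{H^s}\le Cm\|\rho\|_{H^s}+\|f\|_{H^s}$. Next,
\[
\mathcal Dq=2n\cdot\nabla\Delta^{-1}\partial_zq+n\cdot F+\big((a+\rho)\cdot\nabla n\big)\cdot\rho-\ep[\Delta,n]\cdot\rho .
\]
Apply $\Delta$ to this equation. The term $2n\cdot\nabla\partial_zq$ appears on the left, from $[\Delta,W\partial_z]q$, and also on the right. It cancels, and therefore
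\[
\|\mathcal D\Delta q\|_{H^{s-2}}\le C\big(\|\rho\|_{H^{s-1}}+m\|\rho\|_{H^s}+\|f\|_{H^s}+\ep\|\nabla\rho\|_{H^s}\big).
\]

We use the norms $\|v\|_{j,\tau}^2=\sum_{|\alpha|\le j}\tau^{2(\alpha_2+\alpha_3)}\|\partial^\alpha v\|_2^2$. Each term of $[\partial^\alpha,W\partial_z]$ trades at least one $y$-derivative for $\partial_z$. So these commutators contribute at most $C\tau\|v\|_{j,\tau}^2$ to the energy identity. Fix $\tau$ so that $C\tau\le\gamma_0/8$. Put
\[
N_1=\|\rho\|_{s,\tau},\qquad N_2=\|\Delta q\|_{s-2,\tau},\qquad Y=\|\rho\|_{H^{s-1}}+mN_1+\|f\|_{H^s}.
\]
Since $\|q\|_{H^s}\le C(N_2+\|\rho\|_2)$, the usual commutator estimates for $(a+\rho)\cdot\nabla$ give
\begin{align*}
\tfrac12(N_1^2)'+\ep\|\nabla\rho\|_{s,\tau}^2&\le\tfrac{\gamma_0}8N_1^2+CN_1(N_2+Y),\\
\tfrac12(N_2^2)'&\le\tfrac{\gamma_0}8N_2^2+CN_2\big(Y+\ep\|\nabla\rho\|_{s,\tau}\big).
\end{align*}
Let $\cN^2=N_1^2+\Lambda N_2^2$, with $\Lambda$ so large that $CN_1N_2\le\frac{\gamma_0}8\cN^2$. The last term is absorbed by the viscosity, at the cost of $C\ep\cN^2$. Finally $C\|\rho\|_{H^{s-1}}\le\frac{\gamma_0}8\cN+C\|P_*\rho\|_2$ if $k_*$ is large. The period enters only the constants multiplying $m$.
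\end{proof}

Fix $k_*$ valid for both values of $s$, and let
\[
\gamma=\sup\{\re\lambda:\ \lambda\in\operatorname{spec}L_k,\ |k|\le k_*\}\ge\gamma_0 .
\]

\begin{lemma}\label{semi}
For each $k$, the spectrum of $L_k$ in $\{\re\lambda>0\}$ consists of isolated eigenvalues of finite multiplicity. The eigenfunctions belong to every $H^j$ and are divergence free. The supremum $\gamma$ is attained at an eigenvalue $\lambda_0$ of some $L_{k_0}$ with $k_0\ne0$. There is an integer $J\ge0$ such that
\[
\|e^{tL_k}\|\le C(1+t)^Je^{\gamma t}\qquad(t\ge0,\ |k|\le k_*).
\]
\end{lemma}

\begin{proof}
The first two terms in \eqref{L} form a triangular matrix multiplier with imaginary spectrum. The third is the product of $n\cdot{}$ and the Fourier multiplier $2k\xi/|\xi|^2$, so it is compact. The analytic Fredholm theorem gives the first assertion.

For $k\ne0$ the third term gains a derivative, so eigenfunctions are smooth by bootstrapping. Taking the divergence of $L_k\phi=\lambda\phi$ gives $(\lambda+ikW)\dv\phi=0$. Also $L_0^2=0$.

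The symbol $2k\xi/|\xi|^2$ is continuous in $k\in\R$ with values in $L^4_\eta$, and $\|n\cdot\phi\|_{4/3}\le C\|\phi\|_2$. By the Hausdorff--Young inequality, $L_k$ is norm continuous in $k$. Upper semicontinuity of the spectrum shows that $\gamma$ is attained.

Given $\bar k$, choose a line $\re\lambda=\gamma'\in(0,\gamma)$ which misses $\operatorname{spec}L_{\bar k}$. For $k$ near $\bar k$, the Riesz projection for the spectrum to the right of this line is continuous in $k$ and has constant finite rank. On its kernel, $e^{tL_k}=O(e^{\gamma't})$ by Cauchy's formula. On its range, the stated bound follows by Schur triangularization. Compactness of $[-k_*,k_*]$ completes the proof.
\end{proof}

Let $\Theta(t)=e^{\gamma(t-T)}$.

\begin{proposition}\label{pert}
There is $\delta_0>0$ with the following property, on $\R^3$ and for the period $2\pi/|k_0|$. Let $0\le\delta_1\le\delta_0$ and $\ep\le\mu\le\delta_0T^{-J-1}$. Assume that on $[0,T]$
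\[
\|a\|_{W^{s+1,\infty}}\le\delta_0\Theta+\mu,\qquad\|f\|_{H^s}\le\delta_1\Theta^2+\mu\Theta .
\]
Then the solution of \eqref{rho} exists on $[0,T]$, and $\|\rho\|_{H^s}\le C(\delta_1\Theta^2+\mu T^{J+1}\Theta)$.
\end{proposition}

\begin{proof}
Put $e=\delta_1\Theta^2+\mu T^{J+1}\Theta$ and $\mathcal IF(t)=\int_0^t(1+t-t')^Je^{\gamma(t-t')}F(t')\,dt'$. We have $\mathcal I\Theta\le CT^{J+1}\Theta$ and $\mathcal I\Theta^j\le C\Theta^j$ for $j=2,3$. Consequently
\[
\mathcal I\|f\|_{H^s}\le Ce,\qquad\mathcal I(\Theta e)\le Ce,\qquad\mu\,\mathcal Ie\le C\delta_0e .
\]
As long as $\cN(\rho)\le Me$, we have $m+\ep\le C(1+M)\delta_0\Theta+2\mu$. Duhamel's formula for $L$ and Lemma \ref{semi} then give
\[
\|P_*\rho\|_2\le C\,\mathcal I\big((m+\ep)\cN+\|f\|_{H^s}\big)\le C\big(1+M(1+M)\delta_0\big)e .
\]
If $(1+M)\delta_0$ is small, the rate in Lemma \ref{energy} is at most $3\gamma/4$. Since $e^{-\gamma t}e(t)$ is nondecreasing, that lemma yields $\cN\le C_1(1+M(1+M)\delta_0)e$. We take $M=4C_1$ and then $\delta_0$ small, and conclude by continuity.
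\end{proof}

Let $\phi_0$ be an eigenfunction for $\lambda_0$. We shall always take $\beta$ so small that $\ep T^{J+1}\to0$.

\begin{corollary}\label{wave}
There are constants $\delta_2,y_0>0$ and a divergence-free field $g$, of period $2\pi/|k_0|$ in $z$, such that
\begin{gather*}
\partial_tg-\ep\Delta g+\PP\big[\cB(\bW,g)+g\cdot\nabla g\big]=0,\qquad g(0)=\delta_2\re\big(e^{-\lambda_0T+ik_0z}\phi_0\big),\\
\|g\|_{H^7(\mathbb T\times\R^2)}+\|g\|_{W^{5,\infty}}\le\delta_0\Theta\ \text{ on }[0,T],\qquad
\|g\|_{L^2(\mathbb T\times\{|y|<y_0\})}\ge\kappa\ \text{ on }[T-1,T].
\end{gather*}
\end{corollary}

\begin{proof}
Let $a=\delta_2\re(e^{\lambda_0(t-T)+ik_0z}\phi_0)$ and $f=\ep\Delta a-a\cdot\nabla a$. Put $g=a+\rho$, where $\rho$ is given by Proposition \ref{pert} with $s=7$. Then $\|\rho\|_{H^7}\le C(\delta_2^2+\ep T^{J+1})\Theta$. Since $k_0\ne0$, the norm of $a$ in $L^2(\mathbb T\times\{|y|<y_0\})$ is a constant times $\delta_2\Theta$, and this constant is positive for large $y_0$. It remains to fix $\delta_2$ small.
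\end{proof}

\section{The model system}\label{S4}

In this section and the next, finitely many fixed powers of $T$ occur. We choose $\beta$ so small that each of them, with its constant, is at most $\ell^{1/100}$ for large $R$. Note that $\ep=\ell^{-5/3}$.

\begin{lemma}\label{landau}
There is $\kappa_0>0$ such that $U$ is holomorphic on the complex set where $|z|,|y|\le\kappa_0/\ep$ and $|\im y|\le1/4$. On this set
\[
|U-\bW|\le C\ep\,\frac{|z|+\langle y\rangle}{\langle y\rangle^2},\qquad|U_\perp|\le C\ep .
\]
\end{lemma}

\begin{proof}
Let $X=1+8\ep z$, $Y=(X^2+64\ep^2y\cdot y)^{1/2}$ and $D=Y+2\,y\cdot y/(X+Y)$. Since $c=1+32\ep^2$, formula \eqref{vc} becomes
\[
U_1=\frac{X^2+Y^2}{2YD^2}+\frac{64\ep^2(y\cdot y)^2}{(X+Y)^2YD^2},\qquad
U_\perp=\frac{8\ep y}{YD^2}\Big(\frac X2-\frac{y\cdot y}{X+Y}\Big).
\]
On the stated set, $|1+y\cdot y|\ge\kappa\langle y\rangle^2$. Moreover $X$, $Y$ and $D/(1+y\cdot y)$ are all $1+O(\ep|z|+\ep|y|)$. The estimates follow.
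\end{proof}

We use the Gevrey norms
\[
\|f\|_{G^p}=\sum_\alpha\frac{T^{6\alpha_1}}{(\alpha!)^2}\|\partial^\alpha f\|_p,\qquad\|f\|_{\mathcal G}=\|f\|_{G^\infty}+\|\nabla f\|_{G^\infty}.
\]
By Leibniz' rule, $\|fg\|_{G^p}\le\|f\|_{G^\infty}\|g\|_{G^p}$. Bounded Fourier multipliers act on $G^2$. A \emph{cutoff of scale $d$} is a function $0\le\chi\le1$ with $|\partial^\alpha\chi|\le(C/d)^{|\alpha|}(\alpha!)^{3/2}$. Such a cutoff exists between any two concentric balls whose radii differ by $d$, by mollification with a Gevrey kernel. If $d\ge T^6$, then $\|\chi\|_{\mathcal G}\le C$.

Let $\chi_0$ be a cutoff of scale $\ell$, equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$. Put
\[
E=\chi_0(U-\bW),\qquad\bar U=\bW+E .
\]
Lemma \ref{landau} and Cauchy's estimates give
\begin{equation}\label{E}
\|E\|_{\mathcal G}\le C\ep\ell=C\ell^{-2/3},\qquad|\partial^\alpha U|\le C^{|\alpha|+1}\alpha!\,\ell^{-\alpha_1}\langle y\rangle^{-2}\quad\text{on }B_\ell .
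\end{equation}

We call a measurable field $\cH$ \emph{admissible} if, for almost all $t\in(0,T)$, it is supported in $B_\ell$ and $\|\cH(t)\|_{\mathcal G}\le\ell^{-2/3}$. No regularity in time is required. The model system on $\R^3$ is
\begin{equation}\label{model}
\partial_t\zeta-\ep\Delta\zeta+\PP\big[\cB(\zeta,\bar U+\cH+g)+\zeta\cdot\nabla\zeta+\cB(\cH,\bar U)+\cB(E+\cH,g)\big]=0,\quad\zeta(0)=0 .
\end{equation}
With $V=\bar U+\cH+g+\zeta$, the bracket equals
\begin{equation}\label{bracket}
V\cdot\nabla V-\cH\cdot\nabla\cH-\bar U\cdot\nabla\bar U-\cB(\bW,g)-g\cdot\nabla g .
\end{equation}
Suppose that $\cH(t)$ is the gradient of a harmonic function in a ball $\Omega\subset B_\ell$. Then $\cH$, $\Delta\cH$ and $\cH\cdot\nabla\cH$ are orthogonal to $C^\infty_{c,\sigma}(\Omega)$. Hence \emph{$V-U$ is a weak solution of the perturbed system in $\Omega\times(0,T)$ with datum $g(0)$.}

\begin{proposition}\label{modelprop}
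For every admissible $\cH$, system \eqref{model} has a solution on $[0,T]$ with $\|\zeta\|_{H^4}\le\ell^{-1/8}$. In particular
\begin{equation}\label{V}
\|V\|_{W^{1,\infty}}\le C,\qquad\|\nabla(V-\cH)\|_{L^2(B_\ell)}\le C\ell^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the slowly varying part.} Let $P$ be the projection onto $|k|\le T^{-3}$, $|\eta_1|,|\eta_2|\le T^3$. In the divergence-free part of $PL^2$, solve the ordinary differential equation
\[
\partial_t\zeta^\flat-\ep\Delta\zeta^\flat+P\PP F=0,\qquad F=\cB(\zeta^\flat,\bar U+\cH)+\zeta^\flat\cdot\nabla\zeta^\flat+\cB(\cH,\bar U),\qquad\zeta^\flat(0)=0 .
\]
Bernstein's inequality gives $\|\nabla\zeta^\flat\|_{G^2}+\|\zeta^\flat\|_{G^\infty}\le CT^3\|\zeta^\flat\|_{G^2}$. By \eqref{E},
\[
\|\cB(\cH,\bar U)\|_{G^2}\le C\ell^{-2/3}\|\langle y\rangle^{-2}\|_{L^2(B_\ell)}\le C\ell^{-1/6}.
\]
The last term of $L\zeta^\flat$ in \eqref{L} equals $2\QQ(W\partial_z\zeta^\flat)$, and $\|\partial_z\zeta^\flat\|_{G^2}\le T^{-3}\|\zeta^\flat\|_{G^2}$. So the equation reads $\partial_t\zeta^\flat=N_0\zeta^\flat+F_1$, where $N_0v=-P(n\cdot v)e_1$ and
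\[
\|F_1\|_{G^2}\le C\big(T^{-3}+\ep T^6+T^3\ell^{-2/3}+T^6\|\zeta^\flat\|_{G^2}\big)\|\zeta^\flat\|_{G^2}+C\ell^{-1/6}.
\]
The operator $N_0$ is bounded on $G^2$ and $N_0^2=0$, so $e^{tN_0}=1+tN_0$. Duhamel's formula gives $\sup\|\zeta^\flat\|_{G^2}\le CT^2\sup\|F_1\|_{G^2}$. By a continuity argument, $\zeta^\flat$ exists on $[0,T]$ and
\[
\|\zeta^\flat\|_{G^2}\le CT^2\ell^{-1/6},\qquad\|F\|_{G^2}\le1 .
\]

\emph{Step 2: the truncation error is smaller than the initial wave.} On the frequency support of $1-P$, the symbol $\varsigma=\max(T^6|k|,|\eta_1|,|\eta_2|)$ satisfies $\varsigma\ge T^3$ and $\langle\xi\rangle\le C\varsigma$. Also $\|\varsigma^j\hat F\|_2\le C(j!)^2\|F\|_{G^2}$ for all $j$. Taking $j=\lfloor T\rfloor$, we get
\[
\|(1-P)F\|_{H^4}\le CT^{-3(j-4)}j^{2j}\le CT^{12-j}\le\tfrac12\ell^{-1/7}e^{-\gamma T}.
\]

\emph{Step 3: the remainder.} The field $\rho=\zeta-\zeta^\flat$ must solve \eqref{rho} with
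\[
a=E+\cH+\zeta^\flat+g,\qquad f=-\cB(E+\cH+\zeta^\flat,g)-(1-P)F .
\]
Since $\|g\|_{H^5(B_{2\ell})}\le C\ell^{1/2}\Theta$, we have $\|\cB(E+\cH,g)\|_{H^4}\le C\ell^{-1/6}\Theta$. Moreover $\zeta^\flat$ is bounded by $CT^5\ell^{-1/6}$ in $H^5\cap W^{5,\infty}$. Thus Proposition \ref{pert} applies with $s=4$, $\delta_1=0$ and $\mu=\ell^{-1/7}$. It gives $\|\rho\|_{H^4}\le CT^{J+1}\ell^{-1/7}$, and the bound on $\zeta$ follows. Then \eqref{V} follows from \eqref{E} and Corollary \ref{wave}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S5}

Let $N=\lceil T\rceil$ and $d=\ell/(6N)$. Consider concentric balls $\Omega\supset\Omega'\supset\Omega''\supset\Omega'''$ in $B_\ell$, centred at $0$, with radii at least $\ell/2$ and decreasing by $d$ at each step. Let $\chi,\psi$ be cutoffs of scale $d$ such that $\chi\in C_c^\infty(\Omega)$ equals $1$ on $\Omega'$ and $\psi\in C_c^\infty(\Omega'')$ equals $1$ on $\Omega'''$.

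We use the Bogovski\u\i\ operator $\mathcal K$ of the ball $\Omega$ \cite[Section III.3]{Ga}. It maps $C_c^\infty(\Omega)$ into $C_c^\infty(\Omega)^3$, and $\dv\mathcal Kf=f$ when $\int f=0$. With constants independent of the radius, $\|\nabla^{i+1}\mathcal Kf\|_2\le C\|\nabla^if\|_2$ for $i=0,1$. In particular $\|\mathcal Kf\|_2\le C\ell\|f\|_2$. For $f\in C_c^\infty(\Omega')$ and $F\in L^2(\Omega)^3$ define
\[
\mathcal Sf=\chi\nabla\Delta^{-1}f-\mathcal K(\nabla\chi\cdot\nabla\Delta^{-1}f),\qquad\Pi F=\QQ\big(\chi F-(\mathcal K^*F)\nabla\chi\big)\big|_{\Omega'}.
\]

\begin{lemma}\label{proj}
$(a)$ If $\phi\in C_c^\infty(\Omega')^3$, then $\phi-\mathcal S\dv\phi\in C^\infty_{c,\sigma}(\Omega)$ and $\langle F,\mathcal S\dv\phi\rangle=\langle\Pi F,\phi\rangle$.

\noindent $(b)$ We have $\|\Pi F\|_2\le CT\|F\|_2$, and $\|\nabla\mathcal Sf\|_{H^i}\le CT\|f\|_{H^i}$ for $i=0,1$.

\noindent $(c)$ If $F$ is a gradient, then $\Pi F=F$ in $\Omega'$. If $\dv F=0$, then $h=\Pi F$ is the gradient of a harmonic function in $\Omega'$, and
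\[
d\|\nabla h\|_{L^2(\Omega'')}+d^{3/2}\|\psi h\|_{\mathcal G}\le CT\|F\|_2 .
\]
\end{lemma}

\begin{proof}
If $f=\dv\phi$, then $\int\nabla\chi\cdot\nabla\Delta^{-1}f=-\int f=0$, and so $\dv\mathcal Sf=f$. The identity in $(a)$ holds because $\QQ$ is self-adjoint. Part $(b)$ follows from $\ell/d\le CT$, the bounds for $\mathcal K$, and
\[
\|\nabla\Delta^{-1}f\|_{L^2(\Omega)}\le C\ell\|\nabla\Delta^{-1}f\|_6\le C\ell\|f\|_2 .
\]
The first claim in $(c)$ follows from $(a)$. For the second, $h$ is a gradient and $\dv h=\dv F$ in $\Omega'$. The interior estimates for harmonic functions, in particular $|\partial^\alpha h|\le(C/d)^{|\alpha|}\alpha!\,Cd^{-3/2}\|h\|_2$ on $\Omega''$, give the stated bound.
\end{proof}

Let $\mathcal C=\{|z|<\ell/4,\ |y|<y_0\}$. The next proposition says that every solution of moderate size follows the wave $g$.

\begin{proposition}\label{local}
Let $w$ be a weak solution in $B_\ell\times(0,T)$ with datum $g(0)+\rho^{\rm in}$, where $\|\rho^{\rm in}\|_{L^2(B_\ell)}\le e^{-T^{3/2}}$. Assume that for almost all $t$
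\begin{equation}\label{hyp}
\|w(t)\|_{L^2(B_\ell)}\le T\ell^{1/2},\qquad\|w(t)\varphi\|_{L^2(B_\ell)}\le T\|\varphi\|_{H^1}\quad\text{for all }\varphi\in H^1(\R^3).
\end{equation}
Then $\|w(t)-g(t)\|_{L^2(\mathcal C)}\le2\ell^{-1/8}$ for almost all $t\in(0,T)$.
\end{proposition}

\begin{proof}
Let $u=U+w$ and $\Omega_j=B_{\ell-3jd}$ for $0\le j\le N$. Starting from $\cH_0=0$, we construct fields $\cH_j$ supported in $B_\ell$, which are gradients of harmonic functions in $\Omega_j$ and satisfy
\begin{equation}\label{ind}
\|\cH_j\|_{L^2(\Omega_j)}\le\ell^{3/5},\qquad\|\cH_j\|_{\mathcal G}\le j\ell^{-3/4}.
\end{equation}
They are admissible because $N\ell^{-3/4}\le\ell^{-2/3}$. Let $\zeta_j$ and $V_j$ be given by Proposition \ref{modelprop}, and put
\[
\rho_j=u-V_j=w-g-\cH_j-\zeta_j,\qquad\mathcal E_j=\esup_te^{-\Gamma t}\|\rho_j(t)\|_{L^2(\Omega_j)} .
\]
We shall show that, for a constant $\Gamma\ge1$ independent of $j$ and $R$,
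\begin{equation}\label{contr}
\mathcal E_{j+1}\le\ell^{-1/7}\mathcal E_j+CT\|\rho^{\rm in}\|_2 .
\end{equation}
Fix $j$ and use Lemma \ref{proj} with $\Omega=\Omega_j$, so that $\Omega'''=\Omega_{j+1}$. Write $\rho=\rho_j$, $V=V_j$ and $\|\rho\|=\|\rho\|_{L^2(\Omega)}$.

\emph{Step 1: definition of $\cH_{j+1}$.} Put $h=\Pi\rho$ and $\cH_{j+1}=\cH_j+\psi h$. By \eqref{hyp} and \eqref{ind}, $\|\rho\|\le2\ell^{3/5}$. Hence $\|\psi h\|_{\mathcal G}\le CTd^{-3/2}\ell^{3/5}\le\ell^{-3/4}$. Since $\Pi\cH_j=\cH_j$ in $\Omega'$, we have
\[
\cH_{j+1}=\Pi(w-g-\zeta_j)\quad\text{in }\Omega_{j+1}.
\]
The $L^2$ norm of this field is at most $CT^2\ell^{1/2}\le\ell^{3/5}$. So \eqref{ind} holds for $j+1$.

For later use, Lemma \ref{proj}$(c)$, \eqref{V} and admissibility give
\begin{equation}\label{hsmall}
\|\nabla(\psi h)\|_2+\|\psi h\cdot\nabla(V-\cH_j)\|_2+\|\psi h\cdot\nabla\cH_j\|_2\le CT\big(d^{-1}+d^{-3/2}\ell^{1/2}+\ell^{-2/3}\big)\|\rho\|\le\ell^{-1/2}\|\rho\| .
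\end{equation}

\emph{Step 2: the rest of $\rho$ is small.} Let $v=\rho-h$ in $\Omega'$, and let $G=u\otimes u-V\otimes V=u\otimes\rho+\rho\otimes V$. Both $u$ and $V$ solve the Navier--Stokes system weakly in $\Omega\times(0,T)$. Test the difference of their equations with $\phi-\mathcal S\dv\phi$, where $\phi\in C_c^\infty(\Omega'\times[0,T))$ is arbitrary. By Lemma \ref{proj}$(a)$ and $\Delta h=0$, we obtain in $\Omega'$
\begin{equation}\label{veq}
\partial_tv-\ep\Delta v+u\cdot\nabla(v+h)+(v+h)\cdot\nabla V+\nabla q=0,\qquad v(0)=\rho^{\rm in}-\Pi\rho^{\rm in},
\end{equation}
where $q$ is defined by $\langle q,f\rangle=-\ep\langle\rho,\Delta\mathcal Sf\rangle-\langle G,\nabla\mathcal Sf\rangle$.

Since $\rho\in L^2_tH^1(\Omega)$, hypothesis \eqref{hyp} gives $G\in L^2_{t,x}$. Then $q\in L^2_{t,x}$ by Lemma \ref{proj}$(b)$ with $i=0$. Thus $\psi v\in L^2_tH^1_0$ and $\partial_t(\psi v)\in L^2_tH^{-1}$, and we may test \eqref{veq} with $\psi^2v$. This gives
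\begin{align*}
\tfrac12\tfrac d{dt}\|\psi v\|_2^2+\ep\|\nabla(\psi v)\|_2^2={}&\ep\||\nabla\psi|v\|_2^2-\int\psi^2\big((v+h)\cdot\nabla V\big)\cdot v\\
&+\int(u\cdot\nabla\psi)\psi|v|^2-\int\psi^2(u\cdot\nabla h)\cdot v+2\langle q,\psi v\cdot\nabla\psi\rangle .
\end{align*}
We have $\|v\|_{L^2(\Omega')}\le CT\|\rho\|$, and \eqref{hyp} gives $\|\,|u|\psi v\|_2\le CT\|\psi v\|_{H^1}$. By \eqref{hyp} and Lemma \ref{proj}$(b)$ with $i=1$, also $|\langle q,f\rangle|\le CT^2\|\rho\|\,\|f\|_{H^1}$. So each term on the second line is at most
\[
CT^2d^{-1}\|\rho\|\,\|\psi v\|_{H^1}\le\tfrac\ep3\|\psi v\|_{H^1}^2+CT^4\ep^{-1}d^{-2}\|\rho\|^2 .
\]
Here $\ep^{-1}d^{-2}\le CT^2\ell^{-1/3}$. The right side of the first line is estimated by \eqref{V} and \eqref{hsmall}. We conclude that
\begin{equation}\label{vest}
\tfrac d{dt}\|\psi v\|_2^2\le\Gamma\|\psi v\|_2^2+CT^6\ell^{-1/3}\|\rho\|^2 .
\end{equation}

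\emph{Step 3: the model solution changes little.} By \eqref{bracket}, $\zeta'=\zeta_{j+1}-\zeta_j$ has zero datum and solves
\[
\partial_t\zeta'-\ep\Delta\zeta'+\PP\big[V_{j+1}\cdot\nabla\zeta'+\zeta'\cdot\nabla V+(V_{j+1}-\cH_{j+1})\cdot\nabla(\psi h)+\psi h\cdot\nabla(V-\cH_j)\big]=0 .
\]
The energy estimate on $\R^3$, with \eqref{V} and \eqref{hsmall}, gives
\begin{equation}\label{zest}
\tfrac d{dt}\|\zeta'\|_2^2\le\Gamma\|\zeta'\|_2^2+C\ell^{-1}\|\rho\|^2 .
\end{equation}
In $\Omega_{j+1}$ we have $\rho_{j+1}=\rho-h-\zeta'=\psi v-\zeta'$. Gronwall's inequality applied to \eqref{vest} and \eqref{zest} now proves \eqref{contr}.

\emph{Step 4: conclusion.} Since $\mathcal E_0\le2\ell^{3/5}$ and $N\ge T$, iteration of \eqref{contr} yields
\[
\|\rho_N(t)\|_{L^2(B_{\ell/2})}\le e^{\Gamma T}\big(2\ell^{3/5-T/7}+CTe^{-T^{3/2}}\big)\le\ell^{-1}.
\]
Finally $w-g=\cH_N+\zeta_N+\rho_N$, where $\|\cH_N\|_{L^2(\mathcal C)}\le C\ell^{-1/6}$ and $\|\zeta_N\|_2\le\ell^{-1/8}$.
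\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the units of the jet, put
\[
w_0=\curl\big(\chi_0\curl(-\Delta)^{-1}g(0)\big).
\]
As $k_0\ne0$, the potential is bounded together with all its derivatives. So $w_0\in C^\infty_{c,\sigma}$ is supported in $B_{2\ell}$, equals $g(0)$ on $B_\ell$, and satisfies $\|w_0\|_{C^m}\le C_me^{-\gamma T}$. Returning to the original units costs a factor $R^{m+2}$. Since $T=R^{2\beta}$, the bounds on $w_0$ follow. The permitted variation of the datum satisfies the hypothesis on $\rho^{\rm in}$ in Proposition \ref{local}.

If \eqref{hyp} holds, then Proposition \ref{local} and Corollary \ref{wave} give
\begin{equation}\label{low}
\|w(t)\|_{L^2(\mathcal C)}\ge\kappa\ell^{1/2}\qquad\text{for almost all }t\in(T-1,T).
\end{equation}

Suppose that $(i)$ fails, so that $\|w(t)\|_{L^{3,\infty}(B_\ell)}\le1$ for almost all $t$. H\"older's inequality in Lorentz spaces and the embedding $H^1\subset L^{6,2}$ give \eqref{hyp}. They also give $\|w(t)\|_{L^2(\mathcal C)}\le C|\mathcal C|^{1/6}\le C\ell^{1/6}$, which contradicts \eqref{low}.

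By \eqref{E}, $\|U\|_{L^p(B_\ell)}\le C\ell^{1/p}$ uniformly for $2\le p\le\infty$. Hence $D_2+D_\infty\le R^\beta=T^{1/2}$ implies \eqref{hyp}. Then \eqref{low} and H\"older's inequality on $\mathcal C$ give $\|w(t)\|_{L^p(\mathcal C)}\ge\kappa\ell^{1/p}$. This proves $(ii)$.
\end{proof}

\section{Proof of Theorem \ref{amp}}\label{S6}

For a vector field $V$ put $\mathcal M[V]\Psi=V\cdot\nabla\Psi-\sum_i\Psi_i\nabla V_i$. The adjoint of $-\cB(U,\cdot)$ is $\mathcal M[U]$. We construct a compactly supported approximate solution of the adjoint system which grows for a time of order $R$.

\begin{lemma}\label{adj}
There are constants $\gamma',\nu_0>0$, a time $T_1\in[\nu_0R,R/100]$, and a real smooth field $\Psi(t)\in C^\infty_{c,\sigma}(B_{R/16})$, $0\le t\le T_1$, such that
\[
\partial_t\Psi-\ep\Delta\Psi-\mathcal M[U]\Psi=\nabla\pi+\mathcal R,
\]
where $\pi$ and $\mathcal R$ are compactly supported in $B_{R/16}$, and
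\[
\|\Psi(0)\|_2+\int_0^{T_1}\|\mathcal R\|_2\,dt\le C,\qquad\|\Psi(T_1)\|_2\ge\kappa e^{\gamma'T_1},\qquad\|\Psi(T_1)\|_\infty\le CR\|\Psi(T_1)\|_2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: truncation in Hermite functions.} Let $\nu>0$ be a small constant, and in this section let $N=\lfloor\nu R\rfloor$. Let $\mathsf h_j(z)=\ep^{1/4}e^{iz}\mathrm h_j(\sqrt\ep z)$, where $\mathrm h_j$ are the normalized Hermite functions. Let $\mathcal F_m$ be the space of fields $\sum_{j\le m}\mathsf h_j(z)\psi_j(y)$ with $\psi_j\in L^2(\R^2)$. Denote by $P_N$ the orthogonal projection onto $\mathcal F_N$, and define $\mathsf n$ by $\mathsf n\mathsf h_j=j\mathsf h_j$.

The operators $Z=\ep z$ and $K=-i\partial_z-1$ change the index $j$ by $\pm1$. For $m<8N$ their norms on $\mathcal F_m$ are at most $\sqrt{2\ep(m+1)}\le4\sqrt\nu$. After conjugation by $2^{\mathsf n}$ these norms are at most $8\sqrt\nu$.

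Take a fixed $\chi\in C_c^\infty(\{|y|<\kappa_0/2\})$ equal to $1$ near $0$, and expand
\[
\bW+\chi(\ep y)(U-\bW)=\sum_{j\ge0}Z^jU_j(y).
\]
By Lemma \ref{landau}, in the norm of $W^{3,\infty}(\R^2)$ we have
\[
\|U_j\|\le C^{j+1},\qquad\|(U_j)_\perp\|\le C^{j+1}\ep,\qquad\|U_0-\bW\|\le C\ep .
\]
Let $U^N=\sum_{j\le N}Z^jU_j$. There is $\kappa_1\in(0,1/16)$ such that $\|U-U^N\|_{W^{1,\infty}(B_{\kappa_1R})}\le C2^{-N}$.

Similarly, let $G=\sum_{j\le N}K^jG_j(\eta)$ be the Taylor polynomial in $K$ of $((1+K)^2+\eta\cdot\eta)^{-1}$, viewed as a Fourier multiplier. Then $|G_j|\le C^{j+1}\langle\eta\rangle^{-2}$ for $|\im\eta|\le1/2$, and
\begin{equation}\label{G}
-\Delta G=1+K^{N+1}(G_{N-1}+2G_N+KG_N).
\end{equation}

Put $\cA=\mathcal M[U^N]\curl\curl G$, which maps smooth elements of $\mathcal F_N$ into $\mathcal F_{3N+3}$. For small $\nu$ the sums in $Z$ and $K$ are dominated by geometric series. Hence on $\mathcal F_N$
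\begin{equation}\label{A}
\cA=\cA_0+\cA_1+\ep\cA_2\cdot\nabla_y,\qquad\|\cA_1\|\le C\sqrt\nu,\qquad\|\cA_2\|\le C .
\end{equation}
Here $\cA_0$ acts on each coefficient $\psi_j$ by $\cA_0=(iW-n\otimes e_1)\PP_1$, and $\PP_1$ is the Leray projector at $k=1$. The three operators $\cA_i$ are also bounded by $C$ on $L^2_zH^s_y$ for $s\le2$. This remains true after conjugation by any of the weights $\varpi=2^{\mathsf n}e^{\pm y_i/2}$, $i=1,2$.

Let $S(t)$ be the solution operator on $\mathcal F_N$ of
\begin{equation}\label{gal}
\partial_t\psi=\ep\Delta_y\psi+P_N(\ep\partial_z^2+\cA)\psi .
\end{equation}
The term $\ep\cA_2\cdot\nabla_y$ is absorbed by the viscosity. So energy estimates give
\begin{equation}\label{wt}
\|S(t)\|\le e^{Ct},\qquad\|\varpi\psi(t)\|_{L^2_zH^2_y}\le Ce^{Ct}\|\varpi\psi(0)\|_{L^2_zH^2_y}.
\end{equation}

\emph{Step 2: growth.} The adjoint of $\cA_0$ maps into the divergence-free fields and equals $L_1$ on them. By Theorem \ref{BGthm} and Lemma \ref{semi}, the spectrum of $\cA_0$ in $\{\re\lambda>0\}$ is therefore nonempty and consists of isolated eigenvalues of finite multiplicity. Choose a line $\re\lambda=\gamma'\in(0,\gamma_0)$ which misses it. Let $Q_+$ be the Riesz projection for the part to the right of this line, and let $Q_-=1-Q_+$. Fix $\tau$ so large that
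\[
\|e^{\tau\cA_0}Q_+\psi\|_2\ge2e^{\gamma'\tau}\|Q_+\psi\|_2,\qquad\|e^{\tau\cA_0}Q_-\psi\|_2\le\tfrac12e^{\gamma'\tau}\|Q_-\psi\|_2 .
\]
Since $W$ and $n$ are Lipschitz, $\|[e^{\ep t\Delta_y},\cA_0]\|\le C\sqrt{\ep t}$. Also $\ep\|\nabla_ye^{\ep t\Delta_y}\|\le\sqrt{\ep/t}$. Duhamel's formula and \eqref{A} give
\[
\|S(\tau)-e^{\ep\tau\Delta_y}e^{\tau\cA_0}\|\le C_\tau(\sqrt\nu+\sqrt\ep).
\]
The operator $e^{\ep\tau\Delta_y}$ is a self-adjoint contraction on $L^2(\R^2)$ which tends strongly to $1$, and $Q_+$ has finite rank on this space. So $Q_+e^{\ep\tau\Delta_y}$ and $e^{\ep\tau\Delta_y}Q_+$ tend to $Q_+$ in norm. It follows that, for small $\nu$ and large $R$, the operator $S(\tau)$ preserves the cone $\|Q_-\psi\|_2\le\|Q_+\psi\|_2$. On this cone it multiplies $\|Q_+\psi\|_2$ by at least $e^{\gamma'\tau}$.

Choose $\varphi\in C_c^\infty(\R^2)$ in the cone with $\|Q_+\varphi\|_2=1$, and solve \eqref{gal} with $\psi(0)=\mathsf h_0\varphi$. Let $T_1\in[\nu_0R,2\nu_0R]$ be a multiple of $\tau$. Put
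\[
A=\curl G\psi,\qquad\Psi_0=\curl A .
\]
Since $\cA_0$ is invertible on the range of $Q_+$, we have $\|Q_+\psi\|_2\le C\|\cA_0\psi\|_2\le C\|\PP_1\psi\|_2$. Moreover $\|\Psi_0-\PP_1\psi\|_2\le C\sqrt\nu\|\psi\|_2$. Therefore
\begin{equation}\label{grow}
\|\Psi_0(T_1)\|_2\ge\kappa\|\psi(T_1)\|_2\ge\kappa' e^{\gamma'T_1}
\end{equation}
with a constant $\kappa'>0$. Parabolic smoothing in $y$ on $[T_1-\tau,T_1]$, and the boundedness of $\partial_z$ on $\mathcal F_{7N}$, give
\begin{equation}\label{smooth}
\|A(T_1)\|_{H^3}\le CR\|\psi(T_1-\tau)\|_2\le CR\|\psi(T_1)\|_2 .
\end{equation}

\emph{Step 3: localization.} Call a term negligible if its $L^2$ norm is at most $Ce^{CT_1-\kappa N}$ on $[0,T_1]$, with constants independent of $\nu_0$. Let $F=\cA\psi=\mathcal M[U^N]\Psi_0$ and $f=(1-P_N)(\ep\partial_z^2+\cA)\psi$. Then $(\partial_t-\ep\Delta)\psi=F-f$.

The term $f$ is negligible because of the weight $2^{\mathsf n}$ in \eqref{wt}. By \eqref{G}, $\|(\Delta G+1)F\|_2\le(C\sqrt\nu)^N\|F\|_2$ is negligible as well. Hence
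\[
(\partial_t-\ep\Delta)\Psi_0=\curl\curl G(F-f)=\mathcal M[U^N]\Psi_0+\nabla\dv GF+\text{negligible terms}.
\]

The fields $A$, $\nabla A$, $\nabla^2A$, $(\partial_t-\ep\Delta)A$ and $\dv GF$ are negligible outside $B_{\kappa_1R/2}$. Indeed, where $|y|\ge\kappa_1R/4$ this follows from the weights $e^{\pm y_i/2}$ in \eqref{wt}. Where $|Z|\ge\kappa_1/4$, we use that each such field $v$ lies in $\mathcal F_{7N}$, so that
\[
\|v\|_{L^2(|Z|\ge\kappa_1/4)}\le(4/\kappa_1)^N\|Z^Nv\|_2\le(16\sqrt\nu/\kappa_1)^N\|v\|_2 .
\]
We fix $\nu$ small enough for all the above.

Let $\chi_1\in C_c^\infty(B_{\kappa_1R})$ be a cutoff of scale $\kappa_1R/2$ equal to $1$ on $B_{\kappa_1R/2}$. Put $\Psi=\curl(\chi_1A)$ and $\pi=\chi_1\dv GF$. Then $\Psi-\Psi_0$ and the remainder $\mathcal R$ are negligible. Finally fix $\nu_0\le1/200$ so small that negligible terms are $O(e^{-\kappa R})$. The stated bounds follow from \eqref{grow}, \eqref{smooth} and $H^2\subset L^\infty$. To obtain a real field, keep whichever of $\re\Psi$ and $\im\Psi$ has the larger $L^2$ norm at time $T_1$.
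\end{proof}

\begin{proof}[Proof of Theorem \ref{amp}]
In the units of the jet, $B=B_{R/16}$ and the time interval is $(0,R/64)$. Put $w_1=\Psi(T_1)$. Let $w$ be a weak solution with datum $aw_1$, and let $M=\esup_t\|w(t)\|_{L^2(B)}$. Testing the equation with $\Psi(T_1-t)$ on $(0,T_1)$ gives
\[
a\|w_1\|_2^2\le M\Big(\|\Psi(0)\|_2+\int_0^{T_1}\|\mathcal R\|_2\,dt\Big)+M^2\int_0^{T_1}\|\nabla\Psi\|_\infty\,dt\le CM+C_RM^2 .
\]
For the linearized system the term $M^2$ is absent. In that case, and in the nonlinear case when $a$ is small depending on $R$, we obtain
\[
M\ge\kappa a\|w_1\|_2^2\ge\kappa R^{-1}e^{\gamma'\nu_0R}\|aw_1\|_\infty .
\]
Passing to the $L^p(B)$ norms, $2\le p\le\infty$, costs only a power of $R$. The theorem follows with $\beta'=\gamma'\nu_0/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} D. Albritton, W. S. O\.za\'nski, Linear and nonlinear instability of vortex columns, arXiv:2310.20674.

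\bibitem{BG} G. K. Batchelor, A. E. Gill, Analysis of the stability of axisymmetric jets, \emph{J. Fluid Mech.} \textbf{14} (1962), 529--551.

\bibitem{Bo} J. Bogn\'ar, \emph{Indefinite Inner Product Spaces}, Springer, 1974.

\bibitem{BP} Z. Bradshaw, D. Palmer, Singular stationary Navier--Stokes flows: examples and stability, arXiv:2606.22291.

\bibitem{BW} Z. Bradshaw, W. Wang, Asymptotic stability for the 3D Navier--Stokes equations in $L^3$ and nearby spaces, arXiv:2409.12918.

\bibitem{CC} C. Cossu, J.-M. Chomaz, Global measures of local convective instabilities, \emph{Phys. Rev. Lett.} \textbf{78} (1997), 4387--4390.

\bibitem{DMS} K. Deguchi, H. Munawar, R. Song, Analysis of inviscid shear instability of axisymmetric flows, arXiv:2601.18029.

\bibitem{DSZ} N. Dencker, J. Sj\"ostrand, M. Zworski, Pseudospectra of semiclassical (pseudo-)differential operators, \emph{Comm. Pure Appl. Math.} \textbf{57} (2004), 384--415.

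\bibitem{DWZ} N. De Nitti, Y. Wang, S. Zhang, Asymptotic stability of Landau solutions to the MHD system and energy decay, arXiv:2604.15910.

\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} \textbf{53} (2000), 1067--1091.

\bibitem{GS} Y. Guo, W. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} \textbf{48} (1995), 861--894.

\bibitem{KP} G. Karch, D. Pilarczyk, Asymptotic stability of Landau solutions to Navier--Stokes system, \emph{Arch. Ration. Mech. Anal.} \textbf{202} (2011), 115--131.

\bibitem{KPS} G. Karch, D. Pilarczyk, M. E. Schonbek, $L^2$-asymptotic stability of singular solutions to the Navier--Stokes system of equations in $\R^3$, \emph{J. Math. Pures Appl.} \textbf{108} (2017), 14--40.

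\bibitem{KS} A. Korolev, V. \v Sver\'ak, On the large-distance asymptotics of steady state solutions of the Navier--Stokes equations in 3D exterior domains, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{28} (2011), 303--313.

\bibitem{Kw} H. Kwon, The role of the pressure in the regularity theory for the Navier--Stokes equations, arXiv:2104.03160.

\bibitem{La} L. D. Landau, A new exact solution of the Navier--Stokes equations, \emph{C. R. (Dokl.) Acad. Sci. URSS} \textbf{43} (1944), 286--288.

\bibitem{LS} M. Lessen, P. J. Singh, The stability of axisymmetric free shear layers, \emph{J. Fluid Mech.} \textbf{60} (1973), 433--457.

\bibitem{LZZ} Y. Y. Li, J. Zhang, T. Zhang, Asymptotic stability of Landau solutions to Navier--Stokes system under $L^p$-perturbations, arXiv:2012.14211.

\bibitem{LZ} Z. Lin, C. Zeng, Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs, \emph{Mem. Amer. Math. Soc.} \textbf{275} (2022).

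\bibitem{Mo} P. J. Morris, The spatial viscous instability of axisymmetric jets, \emph{J. Fluid Mech.} \textbf{77} (1976), 511--529.

\bibitem{Po} L. S. Pontryagin, Hermitian operators in spaces with indefinite metric, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{8} (1944), 243--280.

\bibitem{Re} A. J. Reynolds, Observations of a liquid-into-liquid jet, \emph{J. Fluid Mech.} \textbf{14} (1962), 552--556.

\bibitem{SH} V. Shtern, F. Hussain, Effect of deceleration on jet instability, \emph{J. Fluid Mech.} \textbf{480} (2003), 283--309.

\bibitem{Sv} V. \v Sver\'ak, On Landau's solutions of the Navier--Stokes equations, \emph{J. Math. Sci.} \textbf{179} (2011), 208--228.

\bibitem{Wo} J. Wolf, On the local pressure of the Navier--Stokes equations and related systems, arXiv:1611.01482.

\bibitem{ZZ} Z. Zhao, X. Zheng, Asymptotic stability of homogeneous solutions to Navier--Stokes equations under $L^p$-perturbations, arXiv:2304.00840.

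\end{thebibliography}

\end{document}
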